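\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\h}[1]{\widehat{#1}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{Sharp density bounds for hyperbolic and parabolic corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest measure of a subset of $[0,R]^2$ containing no triple
$$(x,y),\quad (x+t,y),\quad (x,y+1/t),\qquad t>0,$$
is $R^2\exp(-\Theta(\sqrt{\log R}))$. Bulj and Kova\v{c} had placed this quantity between $R\log R$ and $R^2(\log R)^{-1/4+o(1)}$. We also show that every subset of $[0,1]^2$ of measure $\delta\le 1/2$ contains a triple $(x,y)$, $(x+t,y)$, $(x,y+t^2)$ with $t\ge\delta^{C}$. This is optimal up to the value of $C$, and it replaces a doubly exponential bound of Christ, Durcik and Roos.
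\end{abstract}

\maketitle

\section{Introduction}

The corners theorem of Ajtai and Szemer\'edi \cite{AS} states that a dense subset of $\{1,\dots,N\}^2$ contains the vertices $(x,y)$, $(x+t,y)$, $(x,y+t)$ of a right triangle. How small the density may be is a well known problem. Behrend's construction \cite{Behrend} gives corner-free sets of density $\exp(-C\sqrt{\log N})$. In the other direction Shkredov \cite{Shkredov} obtained a doubly logarithmic bound, and Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} reached $\exp(-(\log N)^c)$ for a small $c>0$.

The problem has Euclidean variants in which the legs of the triangle are related nonlinearly. They originate in a theorem of Bourgain \cite{Bourgain88}, extended in \cite{DGR}, which finds $x,x+t,x+t^2$ in any subset of $[0,1]$ of measure $\delta$, with $t$ bounded below in terms of $\delta$. Christ, Durcik and Roos \cite{CDR} proved that a subset of $[0,1]^2$ of measure $\delta\le 1/2$ contains a \emph{parabolic corner}
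\[
(x,y),\quad (x+t,y),\quad (x,y+t^2)
\]
with $t\ge\exp(-\exp(\delta^{-C}))$. Chen and Guo \cite{ChenGuo} treated other polynomial curves. Most recently, motivated by work of Erd\H{o}s and of Graham \cite{Graham} on triangles of prescribed area, Bulj and Kova\v{c} \cite{BK} studied \emph{hyperbolic corners}
\[
(x,y),\quad (x+t,y),\quad (x,y+1/t),\qquad t>0.
\]
These are axis-parallel right triangles of area $1/2$. Let $M(R)$ be the supremum of the Lebesgue measure $|A|$ over measurable sets $A\subset[0,R]^2$ without hyperbolic corners. It is shown in \cite[Theorem 1]{BK} that
\begin{equation}\label{eq:BK}
R\log R\lesssim M(R)\lesssim R^2\Big(\frac{\log\log R}{\log R}\Big)^{1/4},
\end{equation}
which leaves even the power of $R$ undetermined. Our main results give the correct form of the bound for both curves.

\begin{thm}\label{thm:hyp}
There are constants $c,C>0$ such that for all sufficiently large $R$,
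\[
R^2\exp\big(-C\sqrt{\log R}\big)\le M(R)\le R^2\exp\big(-c\sqrt{\log R}\big).
\]
\end{thm}

\begin{thm}\label{thm:par}
There is a constant $C$ such that, for $0<\delta\le 1/2$, every measurable $A\subset[0,1]^2$ with $|A|\ge\delta$ contains a parabolic corner with $t\ge\delta^C$.
\end{thm}

The strip $[0,\delta]\times[0,1]$ has no parabolic corner with $t>\delta$, so both theorems are sharp apart from the constants in the exponents, which we do not determine. The two curves behave differently. To exclude the pattern on $n$ consecutive dyadic scales of $t$, one has to lower the density to $e^{-\Theta(n)}$ for the parabola, but only to $e^{-\Theta(\sqrt n)}$ for the hyperbola.

Graham \cite{Graham} proved that every finite coloring of the plane has monochromatic axis-parallel right triangles of any given area. For measurable colorings we obtain the following quantitative form.

\begin{cor}\label{cor:color}
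The least number of measurable sets without hyperbolic corners needed to cover $[0,R]^2$ is $\exp(\Theta(\sqrt{\log R}))$ as $R\to\infty$.
\end{cor}

\subsection{Contributions of this work:}
One step of our argument parallels the method of Palsson and Romero Acosta \cite{PRA} for their Mattila-Sj\"olin theorem for triangles, which builds on \cite{IMT,IL}. They write the density that counts triangles as a main term plus a high-frequency remainder. They get power decay for the remainder by computing the Hessian of an oscillatory integral and then applying Schur's test. We prove an analogous estimate for corners in Proposition \ref{prop:decay}. The scalar consequences of that proposition are not new. They are forms of the smoothing inequalities of \cite{CDR,BK}; see \cite{HL} for another short proof and \cite{HLY} for finite fields. We need a version for Hilbert space valued functions, and we prove it in full.

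There are three further ingredients.

For the upper bound on $M(R)$ we replace the $L^2$ pigeonholing of scales, used in \cite{Bourgain86,CDR} and in integrated form in \cite{BK}, by a pigeonholing of entropy. This device is familiar from \cite{Hochman,Tao}.

For the lower bound we give a construction based on planar lattices. It pays a large loss of density only once, and after that only a constant factor for each long range of scales. The bookkeeping resembles a permutation branching program \cite{Barrington}. Behrend's spheres are not used.

For Theorem \ref{thm:par} we prove a smoothing inequality relative to a sparse set, Lemma \ref{lem:relative}, in which the density of the set does not appear. It is stated in terms of the box norm, a standard tool for corners \cite{Shkredov,JLLOS}. The idea of passing to an extremal parabolic box and building Frostman measures there comes from the work of Kuca, Orponen and Sahlsten \cite{KOS} on two-point patterns.

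\subsection{Overview of results:}
Theorem \ref{thm:hyp} is proved in Steps 1--3 and Theorem \ref{thm:par} in Steps 4--5.
\begin{itemize}
\item {\bf Step 1:} We split the count of hyperbolic corners at one scale as $\mathcal M+\mathcal R$. The term $\mathcal M$ involves rows and columns averaged at resolution $2^{-w}$, and $\mathcal R$ decays exponentially in $w$.
\item {\bf Step 2:} For a set of density $\delta$ we take $w\approx\log(1/\delta)$. Among $C\log^2(1/\delta)$ scales we find one at which $\mathcal M>|\mathcal R|$.
\item {\bf Step 3:} We construct sets showing that this many scales are needed.
\item {\bf Step 4:} For the parabola we choose an extremal box and bound the main term from below on a large part of the set.
\item {\bf Step 5:} We show that the remainder cannot cancel the main term on all of that part.
\end{itemize}
Implicit constants are absolute. We write $\E$ for a normalized average and $\Z_N=\Z/N\Z$, and we use $\h f(\xi)=\int f(z)e^{-2\pi i z\cdot\xi}\df z$.

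\section{Proof of Theorem \ref{thm:hyp}}

The following estimate is used for both theorems. It will be proved in Section \ref{sec:decay}.

\begin{prop}\label{prop:decay}
There is $\sigma\in(0,1]$ with the following property. Let $\gamma(t)=1/t$ or $\gamma(t)=t^2$, let $\mathcal H$ be a separable Hilbert space, and let $F_1,F_2:\R^2\times[-4,4]\to\mathcal H$ be Borel functions with $\|F_i(\cdot,u)\|_{L^2(\R^2)}\le1$ for every $u$. Suppose that for $i=1$ or for $i=2$,
\begin{equation}\label{eq:cancel}
\Big\|\int_\Delta F_i(\cdot,u)\df u\Big\|_{L^2(\R^2)}\le\ve\qquad\text{for every interval }\Delta\subset[-4,4].
\end{equation}
Then the form
\[
\Lambda(F_1,F_2)=\iint\limits_{[\frac12,2]^2}\iint\limits_{\R^2}\big\langle F_1(x+s,y,t-s),F_2(x,y+\gamma(s),\gamma(t)-\gamma(s))\big\rangle\df x\df y\,\frac{\df t\df s}{ts}
\]
satisfies $|\Lambda(F_1,F_2)|\lesssim\ve^\sigma$.
\end{prop}

\subsection{Proof of Step 1:}
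For real Borel functions $\varphi,\psi\in L^2(\R^2)$ bounded by $1$, put
\[
B(\varphi,\psi)(x,y)=\int_{1/2}^2\varphi(x+t,y)\,\psi(x,y+1/t)\,\frac{\df t}{t}.
\]
Expanding the square gives $\|B(\varphi,\psi)\|_2^2=\Lambda(F_1,F_2)$, where
\[
F_1(x,y,u)=\varphi(x,y)\varphi(x+u,y),\qquad F_2(x,y,v)=\psi(x,y)\psi(x,y+v).
\]
Suppose that the integral of $\varphi$ over every horizontal segment has modulus at most $\ve$, or that the same is true of $\psi$ and vertical segments. Then Proposition \ref{prop:decay} yields
\begin{equation}\label{eq:scalar}
\|B(\varphi,\psi)\|_2^2\lesssim\ve^\sigma\|\varphi\|_2\|\psi\|_2 .
\end{equation}

For $k\in\Z$, let $E^1_k$ and $E^2_k$ denote averaging over dyadic intervals of length $2^k$ in the first and in the second variable, respectively. Let $A$ be a bounded Borel set, $f=\one_A$, and $f_i=E^i_{-w}f$ for an integer $w\ge1$. Then $\langle f,B(f,f)\rangle=\mathcal M+\mathcal R$, where
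\[
\mathcal M=\langle f,B(f_1,f_2)\rangle,\qquad
\mathcal R=\langle f,B(f-f_1,f)\rangle+\langle f,B(f_1,f-f_2)\rangle .
\]
The functions $f$, $f_i$ and $f-f_i$ are bounded by $1$ and have $L^2$ norm at most $|A|^{1/2}$. Estimate \eqref{eq:scalar} applies to both terms of $\mathcal R$ with $\ve=2^{1-w}$. Therefore
\begin{equation}\label{eq:rem}
|\mathcal R|\lesssim2^{-\sigma w/2}|A|.
\end{equation}
If $A$ has no hyperbolic corner, then $\mathcal M+\mathcal R=0$.

\subsection{Proof of Step 2:}
Since $M$ is nondecreasing, it is enough to prove the upper bound for $R=2^n$ with $n$ large. Let $A\subset[0,R)^2$ be a Borel set without hyperbolic corners, with $|A|=\delta R^2>0$, and put $\ell=\log(1/\delta)$. Fix an integer $1\le w\lesssim1+\ell$ for which the bound in \eqref{eq:rem} is less than $\delta^2|A|/3200$.

For $k\le n$ define $h^i_k=\iint E^i_kf\,\log E^i_kf$. By Jensen's inequality, $-\ell|A|\le h^i_k\le0$. For $k<k'\le n$, Pinsker's inequality gives
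\[
h^i_k-h^i_{k'}=\iint E^i_kf\,\log\frac{E^i_kf}{E^i_{k'}f}\ge\frac{\|E^i_kf-E^i_{k'}f\|_1^2}{2|A|}.
\]
In particular $h^i_k$ is nonincreasing in $k$, and telescoping shows that
\[
\sum_{k=0}^{n-5}\Big[\big(h^1_{k-w}-h^1_{k+5}\big)+\big(h^2_{-k-w}-h^2_{-k+5}\big)\Big]\le2(w+5)\ell|A|.
\]
Assume, for a contradiction, that
\begin{equation}\label{eq:many}
\frac{4(w+5)\ell}{n-4}\le10^{-6}.
\end{equation}
Choose $k$ for which the summand is smallest, and replace $A$ by its image under $(x,y)\mapsto(2^{-k}x,2^ky)$. This map preserves area and hyperbolic corners. For the new set, the functions $f_i=E^i_{-w}f$ and $g_i=E^i_5f$ are supported in a rectangle of area $R^2$, and
\begin{equation}\label{eq:flat}
\|f_i-g_i\|_1\le10^{-3}|A|,\qquad i=1,2.
\end{equation}

Choose $(x,y)$ uniformly from $A$ and, independently, $t\in[\frac12,2]$ with density $1/(t\log4)\le3/2$. Let $I(x)$ be the dyadic interval of length $32$ containing $x$. We consider three events.
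\begin{itemize}
\item[(a)] $g_1(x,y)<\delta/20$. The functions $f$ and $g_1$ have the same integral over the set $\{g_1<\delta/20\}$, so this event has probability at most $1/20$.
\item[(b)] $x$ lies in the last sixteenth of $I(x)$. The functions $f$ and $f_1$ have the same integral over this set, and $g_1$ has integral $|A|/16$ there. By \eqref{eq:flat} the probability is at most $1/16+10^{-3}$.
\item[(c)] $x+t\in I(x)$ and $f_1(x+t,y)<g_1(x,y)/2$. This has probability at most
\begin{multline*}
\frac{3}{2|A|}\iint f(x,y)\,\big|\{x'\in I(x):f_1(x',y)<g_1(x',y)/2\}\big|\df x\df y\\
=\frac{48}{|A|}\iint_{\{f_1<g_1/2\}}g_1\le\frac{96}{|A|}\|f_1-g_1\|_1\le0.096 .
\end{multline*}
\end{itemize}
If none of them occurs, then $f_1(x+t,y)\ge\delta/40$. This inequality thus holds with probability at least $3/4$. Since $1/t$ has the same law as $t$, so does the inequality $f_2(x,y+1/t)\ge\delta/40$. Hence
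\[
\mathcal M\ge\frac12\Big(\frac{\delta}{40}\Big)^2|A|>|\mathcal R|,
\]
which is impossible. So \eqref{eq:many} is false, and $(1+\ell)^2\gtrsim n$. This is the upper bound in Theorem \ref{thm:hyp}.

\subsection{Proof of Step 3:}
The construction rests on the next lemma, which will be proved in Section \ref{sec:lattice}. An asterisk denotes an arbitrary entry.

\begin{lem}\label{lem:table}
There is $p>0$ such that the following holds for every sufficiently large integer $K$. Put $\ve=K^{-5}$, $Q=K^7$ and $N=K^{15}$. There is a set $\mathcal T$ of quadruples $(i,j,g,g')$, with integers $0\le i,j<Q/2$ and $g,g'\in\Z_N$, such that
\begin{itemize}
\item[(i)] $\#\mathcal T\ge pQ^2N$;
\item[(ii)] a quadruple in $\mathcal T$ is determined by $(i,j,g)$, and also by $(i,j,g')$;
\item[(iii)] if $\mathcal T$ contains $(i,j,g,g')$, $(i',*,g,*)$ and $(*,j',*,g')$, then there is no $\tau\in[1,K]$ with
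\begin{equation}\label{eq:digits}
|\ve(i'-i)-\tau|\le\ve\quad\text{and}\quad|\ve(j'-j)-1/\tau|\le\ve .
\end{equation}
\end{itemize}
\end{lem}

Take $K=\lceil\exp\sqrt{\log R}\,\rceil$ and $m=\lceil\sqrt{\log R}\,\rceil$. To a point $(x,y)\in\R^2$ we attach the digits
\[
x_k=\Big\lfloor\frac{x}{\ve Q^k}\Big\rfloor\bmod Q,\qquad y_k=\Big\lfloor\frac{Q^ky}{\ve}\Big\rfloor\bmod Q,\qquad1\le k\le m,
\]
with values in $\{0,\dots,Q-1\}$, and the labels
\[
a(x)=\Big\lfloor\frac{Nx}{\ve Q}\Big\rfloor\bmod N,\qquad b(y)=\Big\lfloor\frac{NQ^my}{\ve}\Big\rfloor\bmod N .
\]
As $k$ increases, the digits of $x$ become more significant and those of $y$ less significant. All these quantities have period $\ve Q^{m+1}$ in $x$ and period $\ve$ in $y$. On a period rectangle they are independent and uniformly distributed.

Given $r_1,\dots,r_m\in\Z_N$, let $A_0$ be the set of $(x,y)$ for which there are $g_k,g_k'\in\Z_N$ satisfying
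\begin{equation}\label{eq:chain}
\begin{gathered}
(x_k,y_k,g_k,g'_k)\in\mathcal T\quad(1\le k\le m),\\
g_m=b(y)+r_m,\qquad g_k=g'_{k+1}+r_k\quad(1\le k<m),\qquad g_1'=a(x).
\end{gathered}
\end{equation}
By (ii), this chain can be solved from either end. Thus, for points of $A_0$,
\begin{itemize}
\item $g_k$ is determined by $b(y)$ and the pairs $(x_l,y_l)$ with $l>k$;
\item $g'_k$ is determined by $a(x)$ and the pairs $(x_l,y_l)$ with $l<k$.
\end{itemize}

{\bf Claim 1:} For some choice of $r_1,\dots,r_m$, the periodic set $A_0$ has density at least $p^m/N$.

Choose the $r_k$ independently and uniformly, and solve \eqref{eq:chain} from $k=m$ downwards. Conditionally on the earlier stages, $(x_k,y_k,g_k)$ is uniformly distributed. By (i) and (ii) it extends to a member of $\mathcal T$ with probability at least $p$. The last equation $g_1'=a(x)$ then holds with probability $1/N$. Averaging proves the claim.

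{\bf Claim 2:} $A_0$ has no hyperbolic corner with $t\in[Q^k,KQ^k]$, for any $1\le k\le m$.

Let $t=Q^k\tau$ with $\tau\in[1,K]$, and put $x'=x+t$ and $y'=y+1/t$. Suppose that $(x,y)$, $(x',y)$ and $(x,y')$ lie in $A_0$. We have
\[
\frac{x'}{\ve Q^k}=\frac{x}{\ve Q^k}+\frac\tau\ve,\qquad\frac{Q^ky'}{\ve}=\frac{Q^ky}{\ve}+\frac1{\tau\ve}.
\]
Both increments are at most $K^6<Q/2-1$, and $x_k,y_k<Q/2$, so there is no carry out of the $k$th digit. Hence $x'_l=x_l$ for $l>k$, and $y'_l=y_l$ for $l<k$. Moreover \eqref{eq:digits} holds with $(i,i',j,j')=(x_k,x'_k,y_k,y'_k)$. It follows that $(x',y)$ has the same $g_k$ as $(x,y)$, and that $(x,y')$ has the same $g_k'$ as $(x,y)$. The $k$th quadruples of the three points now contradict (iii).

For $0\le l\le6$, let $A^{(l)}$ be the image of $A_0$ under $(x,y)\mapsto(\lambda_lx,y/\lambda_l)$, where $\lambda_l=K^{l-7}/R$. These sets have the same density as $A_0$. The ranges of $t$ that they exclude cover $[1/R,K^{7m}/R]$. This interval contains $[1/R,R]$, and every hyperbolic corner in $[0,R]^2$ has $t\in[1/R,R]$. Translate the seven sets independently by uniformly chosen points of their period rectangles, and intersect the translates with each other and with $[0,R]^2$. The resulting set has no hyperbolic corner, and its expected measure is at least
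\[
R^2(p^m/N)^7\ge R^2\exp\big(-C\sqrt{\log R}\big).
\]
This completes the proof of Theorem \ref{thm:hyp}.

\begin{rek}
If we also intersect translates of the reflections of the $A^{(l)}$ in one or both axes, we exclude axis-parallel right triangles of area $1/2$ in all four orientations. Only the constant $C$ changes.
\end{rek}

\section{Proof of Theorem \ref{thm:par}}

For a bounded real function $P$ on a rectangle $I\times J$, the box norm is defined by
\[
\|P\|_{I\times J}^4=\E_{x,x'\in I}\,\E_{y,y'\in J}\,P(x,y)P(x,y')P(x',y')P(x',y).
\]
Give $I$ and $J$ normalized Lebesgue measure, and let $P_{IJ}:L^2(J)\to L^2(I)$ be the operator with kernel $P$. Then $\|P\|_{I\times J}$ is the Schatten norm $\|P_{IJ}\|_{S_4}$. In particular it is a norm, and it lies between $|\E P|$ and $\sup|P|$. It is monotone on nonnegative functions.

Put $T=2^{16}$, $X=[0,T)$ and $Y=[0,T^2)$. Let $\mathcal I_j$ be the partition of $X$ into $2^j$ equal intervals, and $\mathcal J_j$ the partition of $Y$ into $4^j$ equal intervals. These intervals, and the boxes $I\times J$ that they form, are said to have \emph{depth} $j$. We write
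\[
\|P\|=\|P\|_{X\times Y},\qquad m_j(P)=\max_{I\in\mathcal I_j,\ J\in\mathcal J_j}\|P\|_{I\times J}.
\]
We say that row $y$ of $P$ is \emph{$\theta$-sparse at depth $j$} if $P(\cdot,y)$ vanishes outside a fraction at most $\theta$ of the intervals in $\mathcal I_j$. Sparse columns are defined in the same way using $\mathcal J_j$. We need two lemmas, which will be proved in Section \ref{sec:box}.

\begin{lem}\label{lem:sparse}
Let $P\ge0$ be a bounded Borel function on $X\times Y$, and let $0<\theta<1$.
\begin{itemize}
\item[(i)] If every row is $\theta$-sparse at depth $j$, then $\|P\|^4\le\theta\,m_j(P)^4$.
\item[(ii)] If every row in a Borel set $Y'\subset Y$ is $(1-\theta)$-sparse at depth $j$, then
\[
\|P\one_{X\times Y'}\|^4\le\theta^{-1}\big(m_j(P)^4-\|P\|^4\big).
\]
\end{itemize}
The same statements hold for columns.
\end{lem}

\begin{lem}\label{lem:relative}
Let $(\varphi_y)_{y\in Y}$ and $(\psi_x)_{x\in X}$ be jointly Borel families of real functions on $\R$, bounded by $1$, with $\varphi_y=0$ off $X$ and $\psi_x=0$ off $Y$. Suppose that in one of the two families, the integral of every function over every interval has modulus at most $\ve$. Put
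\[
\Gamma(x,y;x_0,y_0)=\int_{1/2}^2\varphi_y(x_0+t)\,\psi_x(y_0+t^2)\,\frac{\df t}{t}.
\]
Let $W\subset X\times Y$ be a Borel set such that $\Gamma(x,y;x_0,y_0)\ge\tau>0$ whenever $(x,y)\in W$ and $(x_0,y_0)$ lies in the same box of depth $l$ as $(x,y)$. Then
\[
\|\one_W\|^4\lesssim\tau^{-1}\ve^{\sigma/4}\,m_l(\one_W)^4 .
\]
\end{lem}

Set $\rho=\sigma/24$ and $\theta=1/(10T^2)$. We will choose a large integer $j_0$, and then a small $\eta\in(0,\rho/8]$. Both will be absolute constants, and implicit constants will depend on neither.

\subsection{Proof of Step 4:}
Suppose that $A$ has no parabolic corner with $t\ge t_0:=(\delta/2)^{1/\eta}/(2T)$. It is enough to reach a contradiction, since $t_0\ge\delta^C$ for a suitable $C$.

By a box of level $k$ we mean a product of dyadic intervals of lengths $2^{-k}$ and $4^{-k}$ in $[0,1)^2$. Pass to a compact subset of $A\cap[0,1)^2$ of measure at least $\delta/2$, and replace it by the union of the boxes of a high level that meet it. By compactness, if the level is high enough, the new set $A$ still has no parabolic corner with $t\ge t_0$.

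Among all boxes $I\times J$ of all levels $k\ge0$, choose one that maximizes $2^{-\eta k}\|\one_A\|_{I\times J}$. The maximum exists and is at least $\delta/2$, so $2^{-k}\ge(\delta/2)^{1/\eta}$. Map this box onto $X\times Y$ by a translation and the dilation $(x,y)\mapsto(\lambda x,\lambda^2y)$, where $\lambda=2^kT$. We again write $A$ for the image of $A\cap(I\times J)$. It is a union of boxes of some depth $n>j_0$, it has no parabolic corner with $t\ge1/2$, and
\begin{equation}\label{eq:extremal}
m_j(\one_A)\le2^{\eta j}m\quad\text{for all }j\ge0,\qquad\text{where }m=\|\one_A\|>0 .
\end{equation}

We next place a Frostman measure on each row $A_y=\{x:(x,y)\in A\}$. For $j_0\le j\le n$, give $I\in\mathcal I_j$ the weight $2^{\rho j}|I|$. Let $c_y(I)$ be the least total weight of a cover of $A_y\cap I$ by such intervals contained in $I$. For $j<n$, this is the smaller of the weight of $I$ and the sum of $c_y$ over the children of $I$. Consequently any mass not exceeding $c_y(I)$ can be distributed down the tree so that each subinterval $I'$ receives at most $c_y(I')$.

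Let $H_y$ be the union of those $I\in\mathcal I_{j_0}$ with $c_y(I)\ge|I|$, and distribute mass $|I|$ in each of them. We obtain a function $\mu_y\ge0$ that vanishes off $A_y$ and is constant on intervals of depth $n$. Its averages $\mu_{y,j}$ over the intervals of depth $j$ satisfy
\begin{equation}\label{eq:frostman}
\mu_{y,j_0}=\one_{H_y},\qquad0\le\mu_{y,j}\le2^{\rho j}\quad(j_0\le j\le n),\qquad\mu_{y,n}=\mu_y .
\end{equation}
The same construction on columns gives sets $V_x\subset Y$ and functions $\nu_x$, $\nu_{x,j}$ with the analogous properties. We make the same choices for equal rows and for equal columns, so there are no measurability issues.

The set $A_y\setminus H_y$ has a cover of total weight at most $|X|$. This cover uses a fraction at most $2^{-\rho j}$ of the intervals of depth $j$, and the same holds for columns. Let
\[
A'=\{(x,y)\in A:\ x\in H_y,\ y\in V_x\}.
\]
Lemma \ref{lem:sparse}(i), \eqref{eq:extremal} and the triangle inequality give
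\[
\|\one_{A\setminus A'}\|\le2\sum_{j\ge j_0}2^{-\rho j/4}2^{\eta j}m\le\beta m,\qquad\text{where }\beta=2\sum_{j\ge j_0}2^{-\rho j/8}.
\]
Note that $\beta\to0$ as $j_0\to\infty$. We take $j_0$ so large that $\beta\le1/10$.

Let $G$ be what remains of $A'$ after we remove the four subsets defined by
\[
|H_y|\le(1-\theta)|X|,\qquad|V_x|\le(1-\theta)|Y|,\qquad x\ge T-2,\qquad y\ge T^2-4 .
\]
By Lemma \ref{lem:sparse}(ii) for $P=\one_{A'}$ and $j=j_0$, each of the first two has box norm at most
\[
\theta^{-1/4}\big(2^{4\eta j_0}-(1-\beta)^4\big)^{1/4}m .
\]
This is at most $m/10$ if $j_0$ is large and $\eta$ is small in terms of $j_0$. In each of the last two subsets one coordinate is confined to a single interval of depth $15$. By Lemma \ref{lem:sparse}(i), their box norms are at most $2^{-15/4}2^{15\eta}m\le m/10$. Therefore
\begin{equation}\label{eq:Glarge}
\|\one_G\|\ge m/2 .
\end{equation}

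For $j_0\le j\le n$ define
\[
\mathcal M_j(x,y)=\int_{1/2}^2\mu_{y,j}(x+t)\,\nu_{x,j}(y+t^2)\,\frac{\df t}{t}.
\]
Let $(x,y)\in G$. Then $x+t\in X$ and $y+t^2\in Y$ for all $t\in[\frac12,2]$. Both $X\setminus H_y$ and $Y\setminus V_x$ have measure at most $1/10$. Hence $x+t\in H_y$ and $y+t^2\in V_x$ outside a set of $t$ of measure at most $1/5$. Using also that $A$ has no parabolic corner with $t\ge1/2$, we obtain
\begin{equation}\label{eq:drop}
\mathcal M_{j_0}(x,y)\ge\frac12\quad\text{and}\quad\mathcal M_n(x,y)=0\qquad\text{for }(x,y)\in G .
\end{equation}

\subsection{Proof of Step 5:}
We may assume that $\sum_{j\ge j_0}2^{-\rho j}<1/2$. By \eqref{eq:drop}, for each $(x,y)\in G$ there is $j_0\le j<n$ with $\mathcal M_j(x,y)-\mathcal M_{j+1}(x,y)\ge2^{-\rho j}$. Let $\Gamma_{j,1}$ and $\Gamma_{j,2}$ be the functions $\Gamma$ of Lemma \ref{lem:relative} formed from
\begin{align*}
(\varphi_y,\psi_x)&=2^{-\rho(j+1)}\big(\mu_{y,j}-\mu_{y,j+1},\ \nu_{x,j}\big),\\
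(\varphi_y,\psi_x)&=2^{-\rho(j+1)}\big(\mu_{y,j+1},\ \nu_{x,j}-\nu_{x,j+1}\big),
\end{align*}
respectively. Then
\[
\mathcal M_j(x,y)-\mathcal M_{j+1}(x,y)=2^{2\rho(j+1)}(\Gamma_{j,1}+\Gamma_{j,2})(x,y;x,y).
\]
It follows that $G$ is covered by the sets
\[
W_{j,i}=\big\{(x,y)\in G:\ \Gamma_{j,i}(x,y;x,y)\ge2^{-3\rho j}/8\big\},\qquad j_0\le j<n,\quad i=1,2.
\]

We check the hypotheses of Lemma \ref{lem:relative}. By \eqref{eq:frostman}, all the functions $\varphi_y,\psi_x$ are bounded by $1$. In each pair, the difference has mean zero on every interval of depth $j$, so its integral over any interval is $O(2^{-j})$. Also, $\varphi_y$ and $\psi_x$ are step functions with total variations $O(2^j)$ and $O(4^j)$. So if $(x_0,y_0)$ and $(x,y)$ lie in the same box of depth $2j$, then
\[
|\Gamma_{j,i}(x,y;x_0,y_0)-\Gamma_{j,i}(x,y;x,y)|\lesssim2^j|x-x_0|+4^j|y-y_0|\lesssim2^{-j}.
\]
For large $j_0$ this error is at most $2^{-3\rho j}/16$. Thus the lemma applies to $W_{j,i}$ with $l=2j$, $\tau=2^{-3\rho j}/16$ and $\ve\approx2^{-j}$. Together with \eqref{eq:extremal} it gives
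\[
\|\one_{W_{j,i}}\|^4\lesssim2^{(3\rho+8\eta-\sigma/4)j}m^4\le2^{-\sigma j/12}m^4 .
\]
Therefore $\|\one_G\|\lesssim m\sum_{j\ge j_0}2^{-\sigma j/48}$. If $j_0$ is large enough this contradicts \eqref{eq:Glarge}, and Theorem \ref{thm:par} follows.

\section{Proof of Proposition \ref{prop:decay}}\label{sec:decay}

By the Cauchy--Schwarz inequality, the integral over $\R^2$ in the definition of $\Lambda$ has modulus at most $1$. We may therefore assume $\ve<1$, and for $\kappa\in(0,1)$ the region $|t-s|<\kappa$ contributes $O(\kappa)$. We treat the region $t-s\ge\kappa$. The same argument applies to $t-s\le-\kappa$. Below, $C$ denotes an absolute constant that may change from line to line.

Introduce the variables
\[
u=t-s,\qquad v=\gamma(t)-\gamma(s).
\]
The Jacobian is $w=\gamma'(t)-\gamma'(s)$, and $|w|\ge\kappa/4$ because $\gamma''\ge1/4$ on $[\frac12,2]$. For fixed $u$, the value of $v$ is strictly monotone in $s$. Thus the change of variables is a bijection onto a set $D\subset[-4,4]^2$. The level sets of $u$ and of $v$ in $[\frac12,2]^2$ are connected, so all horizontal and vertical sections of $D$ are intervals. We have
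\begin{equation}\label{eq:fields}
\partial_u=-\frac{\gamma'(s)\partial_t+\gamma'(t)\partial_s}{w},\qquad\partial_v=\frac{\partial_t+\partial_s}{w}.
\end{equation}
By Plancherel's theorem in $(x,y)$, the quantity to be estimated is
\begin{equation}\label{eq:fourier}
\int_{\R^2}\iint_D\big\langle\h F_1(\xi,u),\h F_2(\xi,v)\big\rangle\,e^{2\pi i\Phi_\xi(u,v)}a(u,v)\df u\df v\df\xi,
\end{equation}
where
\[
\Phi_\xi=\xi_1s-\xi_2\gamma(s),\qquad a=\frac1{ts|w|}\lesssim\kappa^{-1}.
\]
By \eqref{eq:fields}, the derivatives in $(u,v)$ of order at most three are $O(\kappa^{-C})$ for $a$ and $O(\kappa^{-C}|\xi|)$ for $\Phi_\xi$. The same formulas give
\[
\partial_u\partial_v\Phi_\xi=\frac{\xi_2\big(\gamma'(t)^2\gamma''(s)-\gamma'(s)^2\gamma''(t)\big)-\xi_1\big(\gamma'(t)\gamma''(s)-\gamma'(s)\gamma''(t)\big)}{w^3},
\]
that is,
\begin{equation}\label{eq:hessian}
\partial_u\partial_v\Phi_\xi=
\begin{cases}
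2\,(t/s-s/t)^{-3}\,(\xi_1u+\xi_2v)&\text{if }\gamma(t)=1/t,\\[2pt]
\frac12u^{-3}\,(2\xi_2v-\xi_1u)&\text{if }\gamma(t)=t^2 .
\end{cases}
\end{equation}
In both cases the last factor is a linear form $\ell_\xi(u,v)$ with $|\nabla\ell_\xi|\ge|\xi|$. The factor in front of it has constant sign and modulus $\gtrsim1$ on $D$.

{\bf Case 1:} $|\xi|>\ve^{-1/2}$. Let $T_\xi:L^2(\mathrm{d}v)\to L^2(\mathrm{d}u)$ be the operator with kernel $\one_D\,a\,e^{2\pi i\Phi_\xi}$. Split $D$ into the three parts on which
\[
|\ell_\xi|\le\kappa^4|\xi|,\qquad\ell_\xi>\kappa^4|\xi|,\qquad\ell_\xi<-\kappa^4|\xi| .
\]
The first part has area $O(\kappa^4)$, so the corresponding operator has Hilbert--Schmidt norm $O(\kappa)$.

Let $D'$ be one of the other two parts, and let $T'$ be its operator. The sections of $D'$ are still intervals. Hence the kernel of $T'^*T'$ is an integral over an interval,
\[
k(v',v)=\int a(u,v)a(u,v')e^{2\pi i\Psi(u)}\df u,\qquad\Psi(u)=\Phi_\xi(u,v)-\Phi_\xi(u,v').
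\]
For $u$ in that interval, the segment from $(u,v)$ to $(u,v')$ lies in $D'$. Integrating along it and using \eqref{eq:hessian}, we find
\[
|\Psi'(u)|\gtrsim\kappa^4|\xi||v-v'|,\qquad|\Psi''(u)|\lesssim\kappa^{-C}|\xi||v-v'| .
\]
The trivial bound and one integration by parts, with its boundary terms, give
\[
|k(v',v)|\lesssim\kappa^{-C}\min\big\{1,(|\xi||v-v'|)^{-1}\big\}\le\kappa^{-C}|\xi|^{-1/2}|v-v'|^{-1/2}.
\]
By Schur's test, $\|T'\|^2\lesssim\kappa^{-C}|\xi|^{-1/2}$. Thus $\|T_\xi\|\lesssim\kappa+\kappa^{-C}\ve^{1/8}$. Expanding in an orthonormal basis shows that the same bound holds on $\mathcal H$-valued functions. By the Cauchy--Schwarz inequality in $\xi$, these frequencies contribute $O(\kappa+\kappa^{-C}\ve^{1/8})$ to \eqref{eq:fourier}.

{\bf Case 2:} $|\xi|\le\ve^{-1/2}$. Suppose that \eqref{eq:cancel} holds for $i=1$. If it holds for $i=2$, exchange the roles of $u$ and $v$. Put $G(\xi,u)=\int_{-4}^u\h F_1(\xi,u')\df u'$, so that $\|G(\cdot,u)\|_{L^2}\le\ve$ for every $u$. Fix $v$, and let $[u_0,u_1]$ be the corresponding section of $D$, which does not depend on $\xi$. Integration by parts gives
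\begin{multline*}
\Big\|\int_{u_0}^{u_1}\h F_1(\xi,u)e^{2\pi i\Phi_\xi(u,v)}a(u,v)\df u\Big\|_{\mathcal H}\\
\lesssim\kappa^{-C}\ve^{-1/2}\Big(\|G(\xi,u_0)\|_{\mathcal H}+\|G(\xi,u_1)\|_{\mathcal H}+\int_{u_0}^{u_1}\|G(\xi,u)\|_{\mathcal H}\df u\Big).
\end{multline*}
The right side has norm $O(\kappa^{-C}\ve^{1/2})$ in $L^2(\mathrm{d}\xi)$. We pair with $\h F_2(\cdot,v)$ and integrate in $v$. These frequencies therefore contribute $O(\kappa^{-C}\ve^{1/2})$.

Altogether $|\Lambda(F_1,F_2)|\lesssim\kappa+\kappa^{-C}\ve^{1/8}$. The proposition follows on taking $\kappa=\ve^\sigma$ with $\sigma=1/(8C+8)$.

\section{Proof of Lemma \ref{lem:table}}\label{sec:lattice}

Let $\mathcal X=\SL_2(\R)/\SL_2(\Z)$ be the space of lattices of covolume one in $\R^2$. It carries an $\SL_2(\R)$-invariant probability measure $\omega$, which is locally a constant multiple of Haar measure. Put $\theta=1/(250\log K)$ and
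\begin{align*}
S&=\{z\in\R^2:\ 2\le z_2\le K,\ |z_1z_2|\le\theta\},\\
S'&=\{z\in\R^2:\ 1\le z_1\le2K^2,\ |z_1z_2|\le3\theta\}.
\end{align*}

{\bf Claim 1:} There is a Borel set $\Omega\subset\mathcal X$ with $\omega(\Omega)\gtrsim1$, contained in a compact set independent of $K$, such that every lattice in $\Omega$ meets $S$ and misses $S'$.

For $(\alpha,\beta,r)\in[0,1]\times[2,3]\times[1,2]$, consider the lattice of covolume one formed by the vectors
\[
z(n,q)=\Big(\frac{n-\alpha q}{r(\beta-\alpha)},\ r(\beta q-n)\Big),\qquad n,q\in\Z .
\]
The parameters $(\alpha,\beta,r)$ are smooth coordinates on a fixed compact part of $\SL_2(\R)$, and on this part the map to $\mathcal X$ has bounded multiplicity. So it suffices to find a set of suitable parameters of Lebesgue measure $\gtrsim1$.

Suppose that $|\alpha q-n|\le\theta/(4q)$ for some $3\le q\le K/8$. Then $2\le\beta q-n\le4q$, and hence $z(n,q)\in S$. We bound the measure of such $\alpha$ by the classical overlap estimate of \cite{DS}. Let $E_q$ be the union of the intervals of radius $\theta/(4q^2)$ about the reduced fractions $n/q\in(0,1)$. Then $|E_q|=\theta\phi(q)/(2q^2)$, where $\phi$ is Euler's function. Since $\sum_{q\le K}\phi(q)/q^2\sim6\pi^{-2}\log K$, for large $K$ we have
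\[
\sum_{3\le q\le K/8}|E_q|\ge\tfrac14\theta\log K .
\]
Let $q<q'$ and $d=\gcd(q,q')$. If the intervals about $n/q$ and $n'/q'$ meet, then $nq'-n'q$ is a nonzero multiple of $d$ of modulus at most $\theta q'/(2q)$. Each such value arises from at most $d$ pairs $(n,n')$. So at most $\theta q'/q$ pairs of intervals meet, and $|E_q\cap E_{q'}|\le\theta^2/(2qq')$. By Bonferroni's inequality,
\[
\Big|\bigcup_{3\le q\le K/8}E_q\Big|\ge\tfrac14\theta\log K-\tfrac14(\theta\log K)^2\gtrsim1 .
\]

Now suppose that $z(n,q)\in S'$. Then $1\le n-\alpha q\le12K^2$ and
\[
|\beta q-n|\le\frac{9\theta}{n-\alpha q}\le\frac12 .
\]
Since $(\beta-\alpha)q=(n-\alpha q)+(\beta q-n)$, we get $1\le q\le2(n-\alpha q)\le24K^2$. Hence $|\beta q-n|\le18\theta/q$. The set of $\beta\in[2,3]$ admitting such an approximation has measure at most
\[
\sum_{q\le24K^2}\frac{36\theta}{q}\le108\,\theta\log K<\frac12 .
\]
Taking $\alpha\in\bigcup E_q$, $\beta$ outside this set, and $r$ arbitrary proves Claim 1.

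We will use the shears
\[
U_x(z_1,z_2)=(z_1+xz_2,\ z_2),\qquad V_y(z_1,z_2)=(z_1,\ z_2+yz_1).
\]

{\bf Claim 2:} Let $\tau\in[1,K]$, and let $Z$ be a matrix with $\|Z-V_{-1/\tau}U_\tau\|\lesssim K\ve$. If $K$ is large, then $ZS\subset S'$.

For $z\in S$ we have $|z_1|\le\theta/2$ and
\[
V_{-1/\tau}U_\tau z=(z_1+\tau z_2,\ -z_1/\tau).
\]
The first coordinate lies in $[2-\theta,K^2+\theta]$. The product of the two coordinates has modulus at most $|z_1z_2|+z_1^2\le2\theta$. Passing to $Zz$ changes each coordinate by $O(K^2\ve)=O(K^{-3})$. It therefore changes their product by $O(K^{-1})$, which is less than $\theta$ for large $K$. This proves Claim 2.

We now define $\mathcal T$. Let $\mathcal B=\{h\in\SL_2(\R):\|h-\mathrm{Id}\|<\ve\}$. Since $\Omega$ lies in a fixed compact set, for $L\in\Omega$ we have $\omega(\mathcal BL)\approx\ve^3$ and $\omega(\mathcal B^{-1}\mathcal BL)\lesssim\ve^3$. Choose a maximal family $\mathcal L\subset\Omega$ for which the sets $\mathcal BL$, $L\in\mathcal L$, are pairwise disjoint. By maximality the sets $\mathcal B^{-1}\mathcal BL$ cover $\Omega$, so $\#\mathcal L\gtrsim\ve^{-3}=N$.

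Choose $2N$ independent random lattices $P_g$ and $P'_g$, $g\in\Z_N$, each with law $\omega$. For integers $0\le i,j<Q/2$ and $L\in\mathcal L$, ask whether there are $g,g'$ with
\begin{equation}\label{eq:match}
U_{-\ve i}P_g\in\mathcal BL\qquad\text{and}\qquad V_{-\ve j}P'_{g'}\in\mathcal BL .
\end{equation}
If so, select one such pair by a fixed rule and put $(i,j,g,g')$ in $\mathcal T$.

For fixed $(i,j)$, each of $g$ and $g'$ determines $L$, because the sets $\mathcal BL$ are disjoint. This gives (ii), and it shows that different triples $(i,j,L)$ produce different quadruples. By the invariance of $\omega$, a given triple produces a quadruple with probability
\[
\big(1-(1-\omega(\mathcal BL))^N\big)^2\gtrsim1 .
\]
Thus the expectation of $\#\mathcal T$ is $\gtrsim Q^2N$, and we fix lattices for which (i) holds.

Finally, suppose that (iii) fails. By \eqref{eq:match} there are $L,L_1,L_2\in\Omega$ and $h,h',h_1,h_2\in\mathcal B$ such that
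\[
U_{-\ve i}P_g=hL,\quad V_{-\ve j}P'_{g'}=h'L,\quad U_{-\ve i'}P_g=h_1L_1,\quad V_{-\ve j'}P'_{g'}=h_2L_2 .
\]
Eliminating $P_g$, $L$ and $P'_{g'}$, we obtain $L_2=ZL_1$, where
\[
Z=h_2^{-1}\,V_{-\ve(j'-j)}\,h'h^{-1}\,U_{\ve(i'-i)}\,h_1 .
\]
The factor $U_{\ve(i'-i)}$ has norm $O(K)$ and the other factors have norm $O(1)$. So \eqref{eq:digits} gives $\|Z-V_{-1/\tau}U_\tau\|\lesssim K\ve$. Since $L_1$ meets $S$, Claim 2 shows that $L_2$ meets $S'$. This contradicts $L_2\in\Omega$.

\section{Proofs of Lemmas \ref{lem:sparse} and \ref{lem:relative}}\label{sec:box}

We use H\"older's inequality for the Schatten norms. Here $S_1$, $S_2$ and $S_\infty$ denote the trace, Hilbert--Schmidt and operator norms.

\subsection{Proof of Lemma \ref{lem:sparse}:}
For $I\in\mathcal I_j$ put $c_I(y,y')=\E_{x\in I}P(x,y)P(x,y')$, and let
\[
c=\E_I\,c_I,\qquad d=\E_I\,c_I^2 .
\]
Then $c^2\le d$ and $\E_{y,y'}\,c^2=\|P\|^4$. Moreover,
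\[
\E_{y,y'}\,d=\E_{I\in\mathcal I_j}\,\E_{J,J'\in\mathcal J_j}\|P_{IJ}^*P_{IJ'}\|_{S_2}^2\le m_j(P)^4 .
\]
If row $y$ is $\theta$-sparse, then $c(y,y')^2\le\theta\,d(y,y')$ by the Cauchy--Schwarz inequality. Averaging gives (i). In the same way, for $y\in Y'$ we have $d-c^2\ge\theta d\ge\theta c^2$. Hence
\[
\theta\,\|P\one_{X\times Y'}\|^4\le\E_{y,y'}(d-c^2)\le m_j(P)^4-\|P\|^4,
\]
which is (ii). For columns, exchange the two variables.

\subsection{Proof of Lemma \ref{lem:relative}:}
Put $P=\one_W$ and $m=m_l(P)$. The intervals $I,I',J,J'$ below have depth $l$, and $I(x)$, $J(y)$ denote those containing $x$ and $y$. Let $\overline\Gamma(x,y)$ be the average of $\Gamma(x,y;x_0,y_0)$ over $(x_0,y_0)\in I(x)\times J(y)$. Then $\overline\Gamma\ge\tau$ on $W$. For a Hilbert--Schmidt operator $Z:L^2(J)\to L^2(I)$, let $\overline\Gamma\circ Z$ be the operator whose kernel is $\overline\Gamma$ times that of $Z$.

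Fix $I'$ and $J'$. For Hilbert--Schmidt operators $M:L^2(I')\to L^2(J')$ and $N_{IJ}:L^2(I)\to L^2(J)$, define
\[
\Xi_{I'J'}(M,N)=\E_{I,J}\operatorname{Tr}\Big(N_{IJ}\,\big[\overline\Gamma\circ(P_{IJ'}MP_{I'J})\big]\Big),
\]
and write $\|N\|_{S_p}=\max_{I,J}\|N_{IJ}\|_{S_p}$. With $M=P_{I'J'}^*$ and $N_{IJ}=P_{IJ}^*$ we have
\begin{equation}\label{eq:cycles}
\E_{I',J'}\,\Xi_{I'J'}(M,N)=\E\,\overline\Gamma(x,y)P(x,y)P(x,y')P(x',y')P(x',y)\ge\tau\|P\|^4 .
\end{equation}
We prove two upper bounds for $\Xi=\Xi_{I'J'}$ and then interpolate.

{\bf Claim 1:} $|\Xi(M,N)|\le2m^2\|M\|_{S_2}\|N\|_{S_\infty}$.

On $I\times J$, the function $\overline\Gamma$ is an integral over $(x_0,y_0,t)$, of total mass $\log4$, of the products $\psi_x(y_0+t^2)\varphi_y(x_0+t)$. Each is a function of $x$ times a function of $y$, both bounded by $1$. Hence $\|\overline\Gamma\circ Z\|_{S_1}\le2\|Z\|_{S_1}$. Since $\|P_{IJ'}MP_{I'J}\|_{S_1}\le m^2\|M\|_{S_2}$, the claim follows.

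{\bf Claim 2:} $|\Xi(M,N)|\lesssim\ve^{\sigma/2}m^2\|M\|_{S_\infty}\|N\|_{S_2}$.

Assume $\|M\|_{S_\infty}=1$. For $x\in X$ and $y\in Y$, define vectors in $L^2(J')$ by
\[
a_x=P(x,\cdot)|_{J'},\qquad b_y=M\big(P(\cdot,y)|_{I'}\big).
\]
The kernel of $P_{IJ'}MP_{I'J}$ is $\langle b_y,a_x\rangle$. By the inequalities of Cauchy--Schwarz and Jensen, $|\Xi(M,N)|^2\le\|N\|_{S_2}^2\,\Sigma$, where
\[
\Sigma=\E_{x_0\in X,\ y_0\in Y}\ \E_{x\in I(x_0),\ y\in J(y_0)}\ \Gamma(x,y;x_0,y_0)^2\,|\langle b_y,a_x\rangle|^2 .
\]
In $\mathcal H=L^2(J')\otimes L^2(J')$ we have $|\langle b_y,a_x\rangle|^2=\langle b_y\otimes\overline{b_y},\,a_x\otimes\overline{a_x}\rangle$. Expanding $\Gamma^2$ therefore gives $\Sigma=T^{-3}\Lambda(F_1,F_2)$, with $\gamma(t)=t^2$ and
\begin{align*}
F_1(x_0,y_0,u)&=\E_{y\in J(y_0)}\ \varphi_y(x_0)\varphi_y(x_0+u)\ b_y\otimes\overline{b_y},\\
F_2(x_0,y_0,v)&=\E_{x\in I(x_0)}\ \psi_x(y_0)\psi_x(y_0+v)\ a_x\otimes\overline{a_x}.
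\end{align*}
Both functions are defined to be zero for $(x_0,y_0)\notin X\times Y$. For any bounded real function $\chi$ on $J$,
\[
\big\|\E_{y\in J}\,\chi(y)\,b_y\otimes\overline{b_y}\big\|_{\mathcal H}^2\le\|\chi\|_\infty^2\,\E_{y,y'\in J}|\langle b_y,b_{y'}\rangle|^2=\|\chi\|_\infty^2\|MP_{I'J}\|_{S_4}^4\le\|\chi\|_\infty^2m^4 .
\]
The same bound holds for the vectors $a_x$, $x\in I$, with $P_{IJ'}$ in place of $MP_{I'J}$. Thus $\|F_1\|_{\mathcal H}$ and $\|F_2\|_{\mathcal H}$ are at most $m^2$ everywhere.

If the family $(\varphi_y)$ is the one with small integrals, take $\chi(y)=\varphi_y(x_0)\int_\Delta\varphi_y(x_0+u)\df u$. This gives $\|\int_\Delta F_1\df u\|_{\mathcal H}\le\ve m^2$ everywhere, for every interval $\Delta$. Otherwise the corresponding bound holds for $F_2$. Proposition \ref{prop:decay} now yields $\Sigma\lesssim\ve^\sigma m^4$, which proves Claim 2.

To interpolate, suppose first that $M$ and all the $N_{IJ}$ have finite rank, and that $\|M\|_{S_4}=\|N\|_{S_4}=1$. For $\zeta\in\mathbb C$, form $M_\zeta$ by raising the nonzero singular values of $M$ to the power $2\zeta$. Form $N_\zeta$ by raising those of each $N_{IJ}$ to the power $2-2\zeta$. Then $\Xi(M_\zeta,N_\zeta)$ is an entire function, bounded on the strip $0\le\operatorname{Re}\zeta\le1$.

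On $\operatorname{Re}\zeta=0$ we have $\|M_\zeta\|_{S_\infty}\le1$ and $\|N_\zeta\|_{S_2}\le1$, so Claim 2 applies. On $\operatorname{Re}\zeta=1$ we have $\|M_\zeta\|_{S_2}\le1$ and $\|N_\zeta\|_{S_\infty}\le1$, so Claim 1 applies. The three lines theorem at $\zeta=1/2$, together with homogeneity, gives
\[
|\Xi(M,N)|\lesssim\ve^{\sigma/4}m^2\|M\|_{S_4}\|N\|_{S_4}.
\]
By Claim 1 this extends to Hilbert--Schmidt operators, on truncating their singular value expansions. The operators in \eqref{eq:cycles} have $S_4$ norms at most $m$. Therefore $\tau\|P\|^4\lesssim\ve^{\sigma/4}m^4$, as required.

\section{Proof of Corollary \ref{cor:color}}

At least $R^2/M(R)$ sets are needed, so the lower bound follows from Theorem \ref{thm:hyp}.

For the upper bound, note that the set $A_0$ of Step 3 is a union of cells of a rectangular grid with $(Q^mN)^2$ cells in each period. It has density at least $\delta_0=p^m/N$. A given cell is missed by $n$ independent random grid translates of $A_0$ with probability at most $e^{-n\delta_0}$. Since $\log(Q^mN)\lesssim\log R$, some $n\lesssim\delta_0^{-1}\log R$ translates of $A_0$ cover the plane. The same is then true of each of the seven sets $A^{(l)}$. Intersect one translate of each, in all possible ways, with $[0,R]^2$. This covers the square by $n^7\le\exp(C\sqrt{\log R})$ measurable sets without hyperbolic corners.

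\end{document}
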